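\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\rank}{rank}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hA}{\hat A}
\newcommand{\hB}{\hat B}
\newcommand{\hd}{\hat\delta}
\newcommand{\ns}[1]{{}^{*}\!#1}

\title{On Minor Testing for Matroids over a Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} We show that one can decide in polynomial time whether the matroid of a given matrix over a fixed finite field has a fixed minor. This is the minor-recognition conjecture of Geelen, Gerards, and Whittle. Two ways of reaching the same minor differ by a submatrix on which a polynomial matrix $D+x\cdot\alpha\beta^\top$ has constant determinant. We study the rows and columns that lie in no such submatrix, and prove that the elements whose deletion or contraction is forced have bounded rank in a suitable tangle. The algorithm therefore has to guess only boundedly many of them. No structure theorem for minor-closed classes is used.

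\section{Introduction}

Let $\F$ be a finite field. Many properties of the matroid of a matrix over $\F$ are described by excluded minors. Examples are regularity \cite{Oxley}, near-regularity \cite{HMZ}, and representability over $\mathrm{GF}(4)$ \cite{GGK}. Using such descriptions in algorithms leads to two questions:
\begin{enumerate}
\item For a fixed matroid $N$, can one decide in polynomial time whether the matroid of a given matrix over $\F$ has a minor isomorphic to $N$? (Minor problem)
\item Can one do so when the elements of the minor and its representation are prescribed? (Rooted problem)
\end{enumerate}
A positive answer to Question 1 is the \emph{minor-recognition conjecture}. Geelen, Gerards, and Whittle \cite{GGWtowards} list it next to Rota's conjecture and the well-quasi-ordering conjecture. For graphs, both questions were answered by Robertson and Seymour \cite{RS13}; Question 2 contains their disjoint paths problem. The conjecture is also known for inputs of bounded branch-width \cite{Hlineny}, and hence, by the grid theorem \cite{GGWgrid}, when $N$ is the matroid of a planar graph. Geelen, Gerards, and Whittle have announced a structure theory designed to settle all three conjectures; see \cite{GGWrota}. To our knowledge, neither this theory nor a proof of the minor-recognition conjecture has been published.

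This paper answers both questions by a different route. The setting can be phrased in the language of Celaya, Kuhlmann, and Weismantel \cite{CKW}. They study rank-one updates $T+x\cdot uv^\top$ over a polynomial ring, forbid certain polynomials as subdeterminants, and exploit the structure that this forces. In our setting the forbidden polynomials are the non-zero constants. We first fix the problem.

\begin{definition}\label{def:instance}
An \emph{instance} consists of a matroid $M$ given by vectors $(v_e)_{e\in E}$ over $\F$, a set $T\subseteq E$ of \emph{roots}, and a subspace $W\subseteq\F^T$. A \emph{solution} is a set $C\subseteq E\setminus T$ with
\[
W=\Big\{z\in\F^T:\sum_{e\in T}z_ev_e\in\operatorname{span}(v_e:e\in C)\Big\}.
\]
An element of $E\setminus T$ is \emph{essential} if solutions exist and it lies in all of them or in none of them.
\end{definition}

Thus $C$ is a solution if contracting $C$ and deleting the other non-roots gives the represented minor $W$.

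A related line of research concerns fragile matroids, in which every non-root is essential. That these have bounded branch-width was conjectured in \cite{GGWtowards,MWZ}, and is part of the reported proof of Rota's conjecture \cite{GH}. For graphs it is the unique linkage theorem \cite{RS21}. Such a bound says that an inessential element exists, but not where it is. Our algorithm needs a stronger statement, which controls the essential elements in the presence of arbitrarily many others.

\subsection{The first non-trivial case}
Suppose that there are two roots and that $M$ has the fundamental matrix
$\left(\begin{smallmatrix}D&\alpha\\ \beta^\top&\nu\end{smallmatrix}\right)$,
where the last row and the last column are the roots. The minor obtained by contracting the rows of $D$ is described by $\nu$. A pivot on an invertible submatrix $D[I,J]$ subtracts $\beta_J^\top D[I,J]^{-1}\alpha_I$ from $\nu$. By the matrix determinant lemma,
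\[
\det\big(D+x\cdot\alpha\beta^\top\big)[I,J]=\det D[I,J]\cdot\big(1+x\cdot\beta_J^\top D[I,J]^{-1}\alpha_I\big).
\]
So the pivot gives another solution exactly when this subdeterminant is constant. The staircase matrices with entries $x$ and $x+1$ from \cite{CKW} have no non-zero constant subdeterminant. Our task will be to show that only boundedly many staircases can be interlocked before such a subdeterminant appears.

\subsection{Statements of the results}

\begin{theorem}\label{thm:algorithm}
Let $\F$ be a finite field and $t\in\N$. There is a deterministic polynomial time algorithm that decides whether an instance with at most $t$ roots has a solution. In particular, for every matroid $N$ one can decide in polynomial time whether the matroid of a given matrix over $\F$ has a minor isomorphic to $N$.
\end{theorem}

The second statement follows by trying all $T$ and $W$. Consequently, every property with finitely many excluded minors, such as near-regularity, can be tested in polynomial time for matroids given over $\F$.

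Let $\lambda(X)=r(X)+r(E\setminus X)-r(E)$. A \emph{tangle of order $k$} is a family of sets with $\lambda<k$ that contains one of $X$ and $E\setminus X$ whenever $\lambda(X)<k$, such that no three members cover $E$ and no member is the complement of a single element. It is an \emph{$s$-tangle} if the complement of each member has more than $s$ elements. A set $S$ with $|S|\le k$ is \emph{independent} in the tangle if $\lambda(X)\ge|S|$ for all members $X\supseteq S$.

\begin{theorem}\label{thm:essential}
For all $\F$ and $t$ there is a number $k$ with the following property. For every $s$, each instance with at most $t$ roots and sufficiently large branch-width has an $s$-tangle of order $k$ in which no $k$ essential elements are independent.
\end{theorem}

Several ideas come from earlier work. Compressing the roots by a field extension appears in \cite{GH}, and blocking sequences are taken from \cite{GGK}. Small certificates for well-linked sets and layers of half-graphs are used for graphs in \cite{DMT}. The last step of the algorithm is recursive understanding, in the form of \cite{LRSZ}.

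\section{Tools}
Let $\F$ have $q$ elements and characteristic $p$. We write $\kappa(Y,Y')$ for the minimum of $\lambda(X)$ over $Y\subseteq X\subseteq E\setminus Y'$. The rows and columns of a matrix $D$ are regarded as the elements of the matroid with fundamental matrix $D$. Then submatrices are minors, and $\lambda(X)$ is the sum of the ranks of the two blocks between $X$ and its complement. Besides Ramsey's theorem, we use the following results.
\begin{itemize}
\item \emph{Grid theorem} \cite{GGWgrid}. An $\F$-representable matroid of sufficiently large branch-width has the matroid of a given grid as a minor.
\item \emph{Linking theorem} (Tutte; see \cite{Oxley}). For disjoint $Y,Y'$ there is a minor on $Y\cup Y'$ in which $\lambda(Y)=\kappa(Y,Y')$.
\item \emph{Pattern theorem} \cite{DOOV}. A matrix over $\F$ with sufficiently many distinct rows contains, after permuting, an \emph{$n$-pattern}. This is an $n\times n$ matrix that is constant above, on, and below the diagonal, but is not constant. Its rank is at least $n-1$.
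\item \emph{Higman's lemma} \cite{Higman}. In an infinite sequence of $d$-tuples of words over a finite alphabet, some tuple is coordinatewise a subword of a later one.
\end{itemize}

A \emph{border} of $D$ is a pair of vectors $\alpha,\beta$ indexed by its rows and its columns. A submatrix $(I,J)$, not necessarily square, is \emph{neutral} if there are $\bx,\by$ with
\[
D[I,J]\bx=-\alpha_I,\qquad \by^\top D[I,J]=-\beta_J^\top,\qquad \beta_J^\top\bx=0 .
\]
For invertible $D[I,J]$ this says that $\det(D+x\cdot\alpha\beta^\top)[I,J]$ is constant.

A solution $C$ is \emph{basic} if it extends to a basis by adding roots. Any solution can be made basic by dropping redundant elements and then adding elements outside the span of $C\cup T$.

\begin{lemma}\label{lem:border}
Let $C$ be a basic solution, and let $D$ be a corresponding fundamental matrix with the roots removed. Over the extension of $\F$ of degree $t^2$, there is a border of $D$ such that $(C\setminus I)\cup J$ is a solution for each neutral $(I,J)$. This solution is basic if $D[I,J]$ is invertible.
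\end{lemma}
\begin{proof}
Write the fundamental matrix as $\left(\begin{smallmatrix}D&U\\V&N\end{smallmatrix}\right)$, and let $\theta$ generate the extension. Put $\omega=(1,\theta,\theta^2,\dots)$, $\omega'=(1,\theta^t,\theta^{2t},\dots)$, $\alpha=U\omega$, and $\beta=V^\top\omega'$. The products $\omega_i\omega'_j$ are linearly independent over $\F$. So neutrality gives matrices $X,Y$ over $\F$ with $D[I,J]X=-U_I$, $Y^\top D[I,J]=-V_J$, and $V_JX=0$. Hence $U_Iz+D[I,J]\bx=0$ is solvable for every $z$, and each solution has $V_J\bx=0$. Thus the new minor again has the fundamental matrix $N$. If $D[I,J]$ is invertible, the exchange is a pivot.
\end{proof}

A \emph{triple} $(A,D,B)$ consists of three matrices of the same shape with a common border. We always put $\delta=B-A$. Let $D^{(m)}$ be the $m\times m$ block matrix with $A$ above, $D$ on, and $B$ below the diagonal. A sequence of $m$ tuples of elements of a matrix is \emph{homogeneous} if it displays some $D^{(m)}$. Repeated elements are allowed, because identifying equal rows or columns preserves neutrality. Every long sequence of tuples of bounded length has a long homogeneous subsequence.

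An entry $(i,j)$ of a triple is \emph{irregular} if $D_{ij}\notin\{A_{ij},B_{ij}\}$. We draw an arc $i\to j$ if $D_{ij}=A_{ij}\ne B_{ij}$, and an arc $j\to i$ if $D_{ij}=B_{ij}\neq A_{ij}$.

\begin{lemma}\label{lem:pump}
If a set of elements of a triple carries an irregular entry or a directed cycle, then its copies contain a non-empty invertible neutral submatrix of some $D^{(m)}$. Here $m$ depends only on $q$ and the size of the set.
\end{lemma}
\begin{proof}
Restrict to an irregular entry or, if there is none, to a shortest directed cycle, which has no chord. Then $D-A$ and $D-B$ are invertible. In terms of the partial sums $X_s=\bx_1+\dots+\bx_s$, the system $D^{(m)}\bx=(v,\dots,v)$ reads
\[
(D-A)X_s=(D-B)X_{s-1}+v-AX_m\qquad(s=1,\dots,m).
\]
So $X_s$ arises from $X_{s-1}$ by a fixed affine bijection. Let $m$ be the order of the affine group. Then $X_m=X_0=0$ is forced, and the recurrence gives exactly one solution. Hence $D^{(m)}$ is invertible, and the choice $v=-\alpha$ shows that it is neutral.
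\end{proof}

A \emph{template} is a pair $(A,B)$ with a border. Its rows and columns are called \emph{threads}, and $i,j$ are \emph{adjacent} if $\delta_{ij}\ne0$. The \emph{label} of a thread is its pair of lines in $A$ and $B$. A \emph{strip} is a matrix formed by finitely many copies of threads, each with its own time. The entry of a row and a column is taken from $A$ if the row is earlier, and from $B$ otherwise. A thread is \emph{rigid} if no copy of it lies in a neutral submatrix of any strip. A template is \emph{rigid} if all its threads are. The border of a rigid template has no zero entry.

Neutral strips can be described dynamically. A \emph{state} has one coordinate for each thread, and a thread may \emph{move} if its coordinate is zero. A move of column $j$ adds a multiple of $\delta_{\cdot j}$ to the row coordinates. A move of row $i$ adds a multiple of $\delta_{i\cdot}$ to the column coordinates. Reading a strip in the order of time, we see that a neutral strip is the same as a sequence of moves
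\begin{equation}\label{eq:states}
\text{from }\ (\alpha+A\bx,\ \beta+B^\top\by)\ \text{ to }\ (\alpha+B\bx,\ \beta+A^\top\by),\qquad\text{where }\beta^\top\bx=0,
\end{equation}
whose coefficients add up to $\bx$ on the columns and to $-\by$ on the rows. Moves are reversible.

\begin{lemma}\label{lem:degree}
The neighbours of a rigid thread are rigid, and the number of their labels is bounded in terms of $q$.
\end{lemma}
\begin{proof}
Whenever a thread may move, it can make the coordinate of a given neighbour zero. The neighbour then moves with coefficient zero, and the first move is undone. This proves the first claim.

Suppose that the neighbours of a rigid row $i$ have very many labels. By the pattern theorem, there are neighbours $j_1,j_2,\dots$ and copies of rows $h_1,h_2,\dots$, placed at the very beginning or end of time, that form a large pattern. We may assume that the border entries and $(A_{ij_s},B_{ij_s})$ do not depend on $s$. If the diagonal value differs from both other values, then Lemma~\ref{lem:pump} contradicts the first claim. Otherwise, after reversing the order if necessary, it equals the value below the diagonal. Place $j_{2s}$, $i$, $j_{2s-1}$ at the times $3s-1$, $3s$, $3s+1$. Together with $h_{2s-1}$ they form a homogeneous sequence with the cycle $h_{2s-1}\to j_{2s}\to i\to j_{2s-1}\to h_{2s-1}$. Again Lemma~\ref{lem:pump} gives a contradiction.
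\end{proof}

A \emph{chain} is a homogeneous sequence for which the entries where $A,D,B$ are not all equal form a connected bipartite graph on the rows and columns of the triple.

\begin{lemma}\label{lem:chain}
Consider a chain with $\rank\delta>\ell$ in some matrix. If $\lambda(X)\le\ell$, then $X$ or its complement contains at most $h$ elements of the chain. Here $h$ depends only on $\ell$ and the length of the tuples.
\end{lemma}
\begin{proof}
If $X$ contains many elements of the chain, then it meets $\ell+2$ tuples in the same non-empty set of positions. This set contains all positions, since otherwise an $(\ell+2)$-pattern crosses the cut. So $X$ contains a whole tuple. If the complement does too, then $\lambda(X)\ge\rank A+\rank B>\ell$.
\end{proof}

\section{Properties of rigid templates}

This section proves the following bound.

\begin{theorem}\label{thm:template}
There is a number $c=c(q)$ such that, in every template, the connected component of a rigid thread has at most $c$ distinct labels.
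\end{theorem}

Threads with equal labels have equal neighbours. So, by Lemma~\ref{lem:degree}, it suffices to show that a rigid template cannot be an arbitrarily long path.

A \emph{window} is a template that is a path: row $1$, column $1$, \dots, row $r$, column $r$. We scale it so that $\delta_{ii}=1$ and $\delta_{i+1,i}=-1$. In a state, the \emph{flow} $a_i$ is the coordinate of row $i$, and the \emph{potential} $b_i$ is the sum of the coordinates of the columns $j\ge i$. A row is \emph{empty} if its flow is zero. A row move changes the potential of an empty row. A move of a column $j<r$ transfers flow between the rows $j$ and $j+1$, provided that their potentials agree.

Let $G$ be the free product of $q$ copies of $(\F,+)$, indexed by $\F$. The \emph{letter} $[a]_b$ is the element $a$ of the copy $b$. The \emph{word} of a state is $[a_1]_{b_1}\cdots[a_r]_{b_r}\in G$. Letters can be moved into empty rows, and adjacent letters of equal potential can be merged. Hence \emph{two states with the same word are joined by moves}. The same holds within any interval of rows.

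A \emph{candidate} is a pair $(\bx,\by)\ne0$ with $\beta^\top\bx=0$. Let $w_L$ and $w_R$ be the words of its two states in \eqref{eq:states}. As $\delta$ is invertible, any sequence of moves between these states has the right totals. Therefore $w_L\neq w_R$ in a rigid window.

We index the rows of both states by the \emph{ends} $v\in\{L,R\}\times[r]$, with the sign $\varepsilon_v=1$ on $L$ and $\varepsilon_v=-1$ on $R$. Let $(a^0,b^0)$ be the flows and potentials for $\bx=\by=0$. In general they range over $(a^0+\cA)\times(b^0+\cB)$, where
\[
\cA=\{(A\bx,B\bx)\},\qquad\cB=\{(\delta^{-\top}B^\top\by,\ \delta^{-\top}A^\top\by)\}.
\]
Both spaces have dimension $r$, and $B\delta^{-1}A=A\delta^{-1}B$. So $\cB=\cA^\perp$ for the form $\sum_v\varepsilon_va_vb_v$. Let $\cA'\subseteq\cA$ be given by $\beta^\top\bx=0$.

\begin{lemma}\label{lem:short}
Let $c_0=2q^{2q+1}+1$. Every rigid window with $r>c_0$ has a candidate such that $w_L\equiv w_R$ modulo the commutator subgroup $G'$, and every interval of rows in either state has a word of length at most $c_0$.
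\end{lemma}
\begin{proof}
Let $\cA''\subseteq\cA'$ be given by the $q$ equations $\sum_{v:\,b^0_v=b}\varepsilon_va_v=0$ for $b\in\F$. Note that $a^0$ satisfies them. Choose $a\in a^0+\cA''$ with minimal support $X$. No non-zero vector of $\cA''$ is supported in $X$. So the vectors of $\cA$ supported in $X$ form a space of dimension at most $q+1$. Hence the projection of $\cB$ to $X$ is the kernel of a linear map $\varphi:\F^X\to\F^{q+1}$.

Give $v\in X$ the weight $(\varphi(b_v^0\bm e_v),\ \varepsilon_va_v\bm e_{b^0_v})\in\F^{2q+1}$, where $\bm e$ denotes unit vectors. Let $Q\subseteq X$ be maximal with total weight zero. By the pigeonhole principle, $|X\setminus Q|<q^{2q+1}$. There is some $b\in b^0+\cB$ that vanishes on $Q$ and equals $b^0$ on $X\setminus Q$. For $(a,b)$, the signed total flow at each potential is still zero, so $w_L\equiv w_R$. Fewer than $q^{2q+1}$ non-empty rows have non-zero potential, which gives the length bound. Finally $(a,b)\ne(a^0,b^0)$, because the words of the latter have length $r$.
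\end{proof}

Now add a column $j^*$ and a row $i^*$ to a window. Put $u_i=\delta_{ij^*}$, $w_j=\delta_{i^*j}$, and
\[
S_j=a_1+\dots+a_j,\qquad \sigma=\sum_{i\le j}u_iw_j-\delta_{i^*j^*}.
\]
Let $\gamma$ be $\sum u_ib_i$ minus the coordinate of $j^*$, and let $\gamma'$ be $\sum w_jS_j$ minus the coordinate of $i^*$. Moves of the window change neither number. The new moves act as follows.
\begin{itemize}
\item The column $j^*$ may move if $\sum u_ib_i=\gamma$. It adds $\xi u_i$ to $a_i$ and $\xi\sigma$ to $\gamma'$, and it keeps $\gamma$.
\item The row $i^*$ may move if $\sum w_jS_j=\gamma'$. It adds $\mu\sum_{j\ge i}w_j$ to $b_i$ and $\mu\sigma$ to $\gamma$, and it keeps $\gamma'$.
\end{itemize}
A sequence of moves is \emph{balanced} if the coefficients of $j^*$ add up to zero, and so do those of $i^*$. A balanced sequence between the two states of a candidate gives a neutral strip.

\begin{lemma}\label{lem:cross}
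Suppose that the extended template is rigid, that $u\ne0$, and that the supports of $u$ and $w$ are sufficiently far from both ends of the window, in terms of $q$. Then $u$ is supported on at most two consecutive rows, and $\sigma=0$. The first claim does not need the row $i^*$.
\end{lemma}
\begin{proof}
Otherwise we show that balanced sequences can swap any two consecutive letters $[a]_b[a']_{b'}$ of a short word. This contradicts Lemma~\ref{lem:short}.

Let $n$ and $n'$ be the first and the last index in the support of $u$. Put the two letters into the rows $n$ and $n+1$, and keep the other letters away from the support. Give the rows $n+1,\dots,n'$ the potential $b'$. Assume for the moment that $j^*$ may move. Use it to empty row $n$. Pass $a'$ units of flow from row $n+1$ through row $n$ to an empty row on the left. Restore the potential $b$ in row $n$, and undo the move of $j^*$. This swaps the letters.

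If $n'\ge n+2$, we enable $j^*$ by adjusting the potential of row $n'$. If $\sigma\ne0$, we adjust $\gamma$ beforehand, as follows. Park all letters to the right of both supports. Enable $j^*$ through the potential of the empty row $n$, and use it to make $\gamma'=0$. Park the new letters as well. Now $i^*$ may move. It gives $\gamma$ any desired value, and it changes the potentials of empty rows only. After the swap we undo these steps.
\end{proof}

For the rest of the section we suppose that there are arbitrarily long rigid paths. By K\H{o}nig's lemma there is a rigid template $(A,B)$ that is a one-way infinite path, scaled as above. For threads that are not consecutive we write $K_{ij}=A_{ij}=B_{ij}$.

We pass to a $(2^{\aleph_0})^+$-saturated nonstandard extension $\ns\N$ of $\N$ with all its relations. A \emph{galaxy} is a maximal set of infinite threads at finite distances from each other. It is a two-way infinite path. An infinite row $i$ defines the standard function $f_i:j\mapsto K_{ij}$ on the standard columns. Likewise, an infinite column $j$ defines a function $g_j$ on the standard rows. Put
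\[
\hA_{ij}=\ns g_j(i),\qquad\hB_{ij}=\ns f_i(j),\qquad\hd=\hB-\hA .
\]
For a standard column $j$ we put $\hA_{ij}=\hB_{ij}=K_{ij}$.

Let $D$ be a finite strip of $(A,B)$ on infinite threads. By transfer, for each $n\in\N$ there is a tuple of standard threads beyond $n+1$ that imitates it. The tuple has the same matrix and border, the same entries with all threads up to $n$, and the same values of the finitely many functions $f_i$ and $g_j$ involved. Choosing such tuples one after the other gives an infinite homogeneous sequence with the triple $(\hA,D,\hB)$. Standard columns may be included as repeated elements. This has two consequences.
\begin{itemize}
\item The template $(\hA,\hB)$ is rigid.
\item By Lemma~\ref{lem:pump}, no triple $(\hA,D,\hB)$ has an irregular entry or a directed cycle.
\end{itemize}
From now on, adjacency of infinite threads refers to $\hd$. Let $P$ be a galaxy. It is \emph{row-regular} if $\sum_{j\in P}\hd_{ij}=0$ for all rows $i\notin P$, and \emph{column-regular} if $\sum_{i\in P}\hd_{ij}=0$ for all columns $j\notin P$. These sums are finite by Lemma~\ref{lem:degree} and part (a) below.

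\begin{lemma}\label{lem:galaxy}
Let $P$ be a galaxy.
\begin{enumerate}
\item[(a)] $P$ is an induced path. Either $(\hA,\hB)=(A,B)$ on all its edges, or $(\hA,\hB)=(B,A)$ on all of them.
\item[(b)] $P$ is row-regular or column-regular.
\item[(c)] Call another galaxy $P'$ \emph{parallel} to $P$ if an edge joins them. Then there is an isomorphism $\pi:P\to P'$ such that each thread has the same neighbours as its image. If $P$ is row-regular, then so is $P'$, and the rows $i$ and $\pi(i)$ of $\hd$ are proportional. The same holds for columns.
\item[(d)] Parallel galaxies are linearly ordered such that $K_{ij}=\hA_{ij}$ if $j$ is a neighbour of $i$ in a later galaxy, and $K_{ij}=\hB_{ij}$ otherwise.
\item[(e)] A non-empty hyperfinite set of neighbours of a row meets an earliest and a latest galaxy.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For consecutive threads, both $A_{ij}$ and $B_{ij}$ occur in strips. So $\{\hA_{ij},\hB_{ij}\}=\{A_{ij},B_{ij}\}$, and the choice of times orients the edges of galaxies in any desired way. Every other edge has a fixed orientation. Hence a chord would give a directed cycle. If the two edges of $P$ at one thread were of different kinds, two copies of this thread with both neighbours between them would give a directed $4$-cycle.

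(b) Let $j^*$ and $i^*$ lie outside $P$, and assume $\hd=\delta$ on $P$ by reversing time. Apply Lemma~\ref{lem:cross} and its transpose to long windows of $P$ in $(\hA,\hB)$. Each of $u$ and $w$ is supported on at most two consecutive positions, and
\begin{equation}\label{eq:schur}
\hd_{i^*j^*}=\sum_{i\le j}u_iw_j\qquad\text{if }u\ne0\text{ or }w\ne0 .
\end{equation}
Reading $P$ in the opposite direction gives $\hd_{i^*j^*}=-\sum_{i>j}u_iw_j$. So $(\sum u_i)(\sum w_j)=0$ for all $i^*$ and $j^*$.

(c) Let $P$ be row-regular. If a row $i^*$ is adjacent to $P$, then $w$ is a multiple of a row $i$ of $P$. By \eqref{eq:schur}, the rows $i^*$ and $i$ of $\hd$ are proportional on all columns. Also by \eqref{eq:schur}, being adjacent to $P$ spreads along $P'$. So each row of $P'$ is proportional to a row of $P$. This map is injective, and it sends consecutive rows to consecutive rows because they share a neighbour. It therefore extends to an isomorphism. Corresponding columns have the same neighbours, as every row adjacent to one of them is proportional to a row of $P$. For the same reason $P'$ is row-regular.

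(d) Two opposite arcs between two galaxies would give a directed cycle. So would three cyclically ordered galaxies.

(e) Consider the rows $h$ that are consecutive to a column of the set. Each is adjacent to one of two fixed columns, by (c). So Lemma~\ref{lem:degree} leaves only finitely many functions $f_h$, and the map $h\mapsto f_h$ is internal. By (d), $j'$ is later than $j$ exactly if $K_{hj'}\ne\ns f_h(j')$ for some $h$ that is consecutive to $j$ but not to $j'$. Thus the order is internal, and it has extreme elements on a hyperfinite set.
\end{proof}

\begin{lemma}\label{lem:regular}
All galaxies are row-regular, or all are column-regular.
\end{lemma}
\begin{proof}
Suppose that $P$ is not column-regular and $\tilde P$ is not row-regular. They are neither equal nor parallel. Fix $r$ in a galaxy beyond both. By Lemma~\ref{lem:galaxy}(d), the later neighbours of a row up to $r$ form an internal set. So by (e) we may replace each of $P$ and $\tilde P$ by the latest galaxy of its class that lies below the galaxy of $r$.

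Choose $j^*$ with $\sum u_i\ne0$ on $P$, and $i^*$ with $\sum w_j\neq0$ on $\tilde P$. Choose long finite intervals $Q\subset P$ and $\tilde Q\subset\tilde P$ around their neighbours. Let $J$ be a hyperfinite window that runs from one of the two galaxies to the other and contains both intervals. We add $j^*$ and $i^*$ to $J$ as follows. On $P$, the two entries of $j^*$ are $\hA$ and $\hB$, in the order given by Lemma~\ref{lem:galaxy}(a). Elsewhere both are $\hA$. On $\tilde P$ the entries of $i^*$ are defined in the same way, and elsewhere both are $\hB$.

We allow $j^*$ to move only in one finite phase, during which all moving threads lie in $Q\cup\{j^*\}$. This phase is at the end of time if $\hd=\delta$ on $P$, and at the beginning otherwise. Likewise, $i^*$ moves only in a phase on $\tilde Q\cup\{i^*\}$. If both phases are on the same side, one follows the other.

No such sequence gives a neutral strip. Indeed, by transfer there is a homogeneous sequence beyond $r$ of imitations of $Q\cup\tilde Q\cup\{i^*,j^*\}$. Its rows have the entries $\hB$, and its columns the entries $\hA$, with all threads of $J$. Use one imitation for each move of the two phases. Since $J$ meets no galaxy later than $P$ or $\tilde P$, Lemma~\ref{lem:galaxy}(d) shows that all entries agree. So the strip is a strip of the rigid template $(A,B)$.

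Now take the candidate from Lemma~\ref{lem:short} for $J$. Put $b^\circ=\gamma/\sum u_i$ and $s^\circ=\gamma'/\sum w_j$. In the phase on $Q$, the column $j^*$ can remove a letter $[a]_{b^\circ}$ and insert it at another place. This is balanced. So the phase can multiply the word by elements of the normal subgroup $H$ generated by all commutators with such letters.

Let $\tau_\mu$ be the automorphism of $G$ that adds $\mu$ to all potentials. In the phase on $\tilde Q$, the row $i^*$ can apply $\tau_\mu$ to a prefix of total flow $s^\circ$. Doing so twice, with opposite signs, turns $gzg'$ into $g\tau_\mu(z)g'$ whenever $g$ has total flow $s^\circ$ and $z$ has total flow $0$. So this phase can multiply the word on the left by elements of the group $\tilde H$ generated by all $g\tau_\mu(z)z^{-1}g^{-1}$. The part of the word before the interval is no obstacle, since cancelling letters can be created inside the interval.

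We claim that $G'\subseteq H\tilde H$. Let $z$ be a commutator of two letters, and choose $\mu$ with $\tau_\mu(z)\in H$. Every element of $G$ has the form $g[a]_{b^\circ}$ with $g$ of total flow $s^\circ$. Modulo $H$, the conjugate of $z$ by this element is $gz\tau_\mu(z)^{-1}g^{-1}\in\tilde H$. This proves the claim.

Hence the two phases can make the words $w_L$ and $w_R$ equal, and moves of $J$ do the rest. Only finitely many words and values $b^\circ,s^\circ$ can occur, so $Q$ and $\tilde Q$ can be chosen long enough in advance. We obtain a neutral strip, a contradiction.
\end{proof}

After transposing, we may assume that all galaxies are row-regular. We return to the finite windows formed by the first $r$ rows and columns. For an end $v=(L,i)$ or $v=(R,i)$, let $K_v\in\F^r$ be row $i$ of $A$ or of $B$, respectively. A \emph{band} is a pair of disjoint intervals of ends that are matched in increasing or in decreasing order. Below, $O(1)$ denotes bounds that do not depend on $r$.

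\begin{lemma}\label{lem:bands}
For each $r$ there is a subspace $Z_r\subseteq\F^r$ of dimension $O(1)$ and a partition of the ends into $O(1)$ single ends and $O(1)$ bands, such that the vectors of matched ends are non-zero multiples of each other modulo $Z_r$.
\end{lemma}
\begin{proof}
First let $i$ and $r-i$ be infinite, and let $P$ be the galaxy of $i$. By Lemma~\ref{lem:galaxy}(a), the ends of $P$ on one side carry the entries $\hB$ on the edges of $P$, and those on the other side carry $\hA$. Call them \emph{late} and \emph{early}. By Lemma~\ref{lem:galaxy}(d), an end $v$ of row $i$ satisfies
\begin{equation}\label{eq:end}
K_v(j)=\ns f_i(j)-\hd_{ij}\cdot\chi(j).
\end{equation}
Here $\chi$ is the indicator of the galaxies later than $P$, with $P$ itself included if $v$ is early.

Let $v$ be late. Consider the columns up to $r$ that are later neighbours of $i$ or $i+1$. If there are none, then $K_v$ and the vector of the next end are restrictions of standard functions. Otherwise let $P'$ be the earliest galaxy that they meet. By \eqref{eq:end} and Lemma~\ref{lem:galaxy}(c), $K_v$ differs by a standard function from a non-zero multiple of the vector of the early end of $\pi(i)$. The same holds for $i+1$ and $\pi(i+1)$. The rows $\pi(i)$ and $\pi(i+1)$ are consecutive and at most $r+2$.

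Let $v$ be early. We first find an earlier galaxy below $r$. Let $j$ be consecutive to $i$. For each standard $n$ there is a row $h$ with $n<h<i-n$ that agrees with $f_i$ on the first $n$ columns and has $K_{hj}=\hA_{ij}$. By overspill this holds for an infinite $n$. Then $f_h=f_i$, so $K_{hj}\ne\hB_{hj}$, and the galaxy of $h$ is earlier than $P$. Now consider the neighbours of $i$ or $i+1$ up to $r$ that are earlier than $P$ but not earlier than $h$. They form an internal set by \eqref{eq:end}. Take the latest galaxy that they meet, and argue as before with its late ends.

By saturation, finitely many standard functions suffice for all $r\in\N$ and all but $O(1)$ rows $i$. Let $Z_r$ be spanned by their restrictions and by the vectors of the rows $r+1$ and $r+2$. Group the ends that are non-zero modulo $Z_r$ into classes of proportional vectors. We have shown that only $O(1)$ classes are singletons. There are at least $r-O(1)$ classes, because the vectors $K_v$ span $\F^r$. As there are $2r$ ends, all but $O(1)$ of them lie in classes of size two. This matching sends consecutive ends to consecutive ends, with $O(1)$ exceptions. Cut at the exceptions, and halve each interval that is matched with itself.
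\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
For a matched pair $e=(v,v')$, with $v$ in the first interval of its band, write $K_{v'}\equiv\mu_eK_v$. Put
\[
\bm p_e=\bm e_v+\mu_e\bm e_{v'},\qquad \bm q_e=\bm e_{v'}-\varepsilon_v\varepsilon_{v'}\mu_e\bm e_v .
\]
If $\bx$ is orthogonal to $\beta$, to $Z_r$, and to the vectors of the single ends, then $(A\bx,B\bx)$ lies in the span of the $\bm p_e$. So this span meets $\cA'$ in dimension $r-O(1)$. All $\bm q_e$ are orthogonal to it. Hence there are $\varphi_e,\psi_e\in\F^{O(1)}$ such that
\[
\sum\xi_e\varphi_e=0\ \Rightarrow\ \sum\xi_e\bm p_e\in\cA',\qquad
\sum\eta_e\psi_e=0\ \Rightarrow\ \sum\eta_e\bm q_e\in\cB .
\]
To \emph{switch off} $e$ is to subtract $a^0_v\bm p_e$ from $a^0$ and $b^0_{v'}\bm q_e$ from $b^0$. Afterwards $v$ is empty and $v'$ has potential $0$. Give $e$ the weight $(a_v^0\varphi_e,\ b^0_{v'}\psi_e,\ a^0_{v'}-\mu_ea^0_v)$. Suppose that we switch off a run of consecutive pairs of a band with total weight zero. Then we stay in $(a^0+\cA')\times(b^0+\cB)$, and both intervals of the run get the trivial word.

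Encode each band as a string with one symbol for each pair. The symbol records the two letters of the pair in $(a^0,b^0)$, its weight, and the total weight of the preceding pairs. For infinitely many $r$, the windows agree in the arrangement of the bands and single ends, in the letters of the single ends, and in the total weights of the bands. By Higman's lemma there are two such windows $r<r'$ for which each string of $r$ is a subword of the corresponding string of $r'$.

The unused pairs of the window $r'$ form runs of weight zero. Switch them all off. This gives a candidate for which $w_L$ and $w_R$ both equal the word of $(a^0,b^0)$ in the window $r$. This contradicts rigidity.
\end{proof}

\section{Proofs of Theorems \ref{thm:essential} and \ref{thm:algorithm}}

\subsection{Proof of Theorem \ref{thm:essential}}
We first find a chain through many elements of an independent set. We then carry its connectivity over to the basis of a solution. There it contradicts Theorem~\ref{thm:template}.

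\begin{lemma}\label{lem:find}
For all $\ell$ and $m$ there is a number $k$ such that, for every $s$, each $\F$-represented matroid of sufficiently large branch-width has an $s$-tangle of order $k$ with the following property. For each independent set $S$ of size $k$, some fundamental matrix contains a chain with $\rank\delta>\ell$. It consists of $m$ tuples of length at most $2\ell+5$, each starting with an element of $S$.
\end{lemma}
\begin{proof}
In a grid, take all horizontal edges and the first vertical path as a basis. The fundamental matrix then contains a strip of a long path. So, after scaling, the grid theorem gives a fundamental matrix containing a chain $\Sigma$ whose triple $(A,A,B)$ is a path. We call its tuples \emph{periods}. Put $n=2\ell+3$. Let $\Sigma^-$ be the part of $\Sigma$ outside the first $n$ threads, and choose the path so that $\Sigma^-$ has $\rank\delta>k$. In the next two paragraphs, ``bounded'' means independent of the number of periods, which is very large.

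Apply Lemma~\ref{lem:chain} to $\Sigma^-$ and the bound $k$, with $h\ge k$. Call a set \emph{small} if it contains at most $h$ elements of $\Sigma^-$. The small sets with $\lambda<k$ form an $s$-tangle. Let $S$ be independent of size $k$. To \emph{prune towards} a set $K\supseteq S\cup\Sigma^-$ is to drop rows and columns outside $K$ as long as all small supersets of $S$ keep $\lambda\ge k$. Each remaining element outside $K$ lies in a small superset of $S$ with $\lambda\le k$. Such sets are closed under union, by submodularity. So one of them contains all these elements.

Prune towards $S\cup\Sigma$, and let $X_1$ be this set. By Lemma~\ref{lem:chain} it meets boundedly many periods. Since $\lambda(X_1)\le k$, we can select very many other periods that all have the same entries with $X_1$. Now prune towards $S$, $\Sigma^-$, and the selected periods, and obtain a set $X_2$. It meets boundedly many selected periods. It also meets boundedly many gaps between them, since otherwise a large pattern would cross the cut. Take a long run of selected periods such that $X_2$ avoids them and the gaps between them. Let $R$ consist of their first $n$ threads, and let $X\subseteq R$ be thread $n$. Then
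\begin{equation}\label{eq:insulated}
\text{each element outside $R$ is constant on each of the first $n-1$ threads of $R$.}
\end{equation}
Moreover $\kappa(S,R)\ge k$. Indeed, a superset of $S$ with $\lambda<k$ has a small complement, which cannot contain $R$ by Lemma~\ref{lem:chain}.

The linking theorem gives a minor on $S\cup R$ with $\lambda(S)\ge k$. Let $Z$ consist of the rows that it deletes and the columns that it contracts. Pivot on a maximal invertible submatrix on $Z$, and remove its elements from $Z$. Now the matrix on $Z$ is zero, and $\kappa(S,R)\geq k$ holds in the submatrix on $S\cup R\cup Z$. Property \eqref{eq:insulated} persists. For this reason, the pivot changes an entry with one of the first $n-1$ threads by an amount that does not depend on the copy of that thread.

Suppose that the block between $S$ and $X$ has few distinct lines. Suppose also that $Z$ has no large family of rows, or of columns, that are pairwise distinct on $S$ and pairwise distinct on $X$. Take maximal such families. Put $z\in Z$ on the side of $R$ if it agrees with a member on $S$, and on the side of $S$ otherwise. In the second case it agrees with a member on $X$. By \eqref{eq:insulated}, this cut has order less than $k$ if $k$ is large, a contradiction.

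So the pattern theorem, applied once or twice, gives many pairs $(e,x)$ or triples $(e,z,x)$ from $S$, $Z$, and $X$ in which consecutive coordinates form patterns. Append the rest of the period of $x$ in $R$, and pass to a homogeneous subsequence. This is a chain, and the first $n-1$ threads give $\rank\delta>\ell$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $D$ be a matrix on $X_0\cup Z$ that has no non-empty invertible neutral submatrix within $Z$. Let $Y,Y'\subseteq X_0$ and $\kappa(Y,Y')\ge\ell$. Then $\kappa(Y,Y')\ge\ell$ holds in a submatrix whose size is bounded in terms of $|X_0|$, $\ell$, and $q$.
\end{lemma}
\begin{proof}
Let $X\supseteq X_0$, and let $(U,U')$ be a partition of $X$ of order less than $\ell$ that separates $Y$ from $Y'$. We find boundedly many elements whose addition raises the order, however they are distributed. Doing this for all such partitions raises $\kappa(Y,Y')$, so $\ell$ rounds suffice.

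An element outside $X$ is a \emph{source} if adding it to $U'$ raises the order, and a \emph{sink} if adding it to $U$ does. Write $v\Rightarrow w$ if adding $v$ to $U$ and $w$ to $U'$ raises the order. There is a path from a source to a sink. Otherwise, adding the reachable elements to $U$ and all others to $U'$ would not raise the order. The elements of a shortest path have the desired property. It remains to bound its length.

Inner elements of the path are neither sources nor sinks. So they alternate between rows and columns. For an inner row $i$ and an inner column $j$, there are values $A_{ij}$ and $B_{ij}$, determined by the entries of $i$ and $j$ with $X$, such that
\[
i\Rightarrow j\ \text{ exactly if }\ D_{ij}\ne A_{ij},\qquad j\Rightarrow i\ \text{ exactly if }\ D_{ij}\ne B_{ij}.
\]
Let the \emph{type} of an element record its kind, its border entry, and its entries with $X$. A very long path contains many non-adjacent segments with the same matrix and the same sequence of types, in which some type occurs three times. As the path has no shortcut, these segments form a homogeneous sequence with the triple $(A,D,B)$.

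By Lemma~\ref{lem:pump} this triple has no irregular entry. So consecutive elements of a segment give arcs $v_{n+1}\to v_n$. Let $v_a$ and $v_b$ have the same type, with $b\ge a+4$. Then $A$ and $B$ differ at $v_a,v_{b-1}$, and the absence of a shortcut gives the arc $v_a\to v_{b-1}$. This closes a directed cycle, contradicting Lemma~\ref{lem:pump}.
\end{proof}

\begin{lemma}\label{lem:triple}
In a triple $(A,D,B)$, let $Y$ be a set of rows, or of columns, with equal labels. Suppose that no copy of them lies in a neutral submatrix of any $D^{(m)}$. Let $Y'$ be a disjoint set of elements on which $A$, $D$, $B$ agree. Then $\kappa(Y,Y')\le2c$ holds in $D$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pump}, $Y$ has no irregular entry. If $Y$ has no neighbour, then $\lambda(Y)\le1$. So assume that it has one.

Call a square submatrix $(I,J)$ \emph{admissible} if $\delta[I,J]=0$ and $H=(D-A)[I,J]$ is invertible. Take $p$ copies of it in different blocks. The linear system on these copies with right-hand side $(v_1,\dots,v_p)$ reads $H\bx_s+A[I,J]\sum_n\bx_n=v_s$. Summing over $s$ gives $\sum\bx_s=H^{-1}\sum v_s$. So the $p$ copies form an invertible neutral submatrix. A pivot on it changes no entry between elements of earlier or later blocks, and none of their border entries.

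Let a column $j\notin J$ be placed in the block of the first copy, or in a block between the first two copies. After the pivot it acts on all earlier and later blocks like the combination
\begin{equation}\label{eq:virtual}
\bm e_j-H^{-1}v,\qquad\text{where }v=(D-B)[I,j]\ \text{ or }\ v=(A-B)[I,j],\text{ respectively.}
\end{equation}
Add all these combinations, and the analogous combinations of rows, as new threads to the template $(A,B)$. Each strip of the enlarged template arises from some $D^{(m)}$ by pivots on neutral submatrices. A neutral submatrix of the strip, together with the pivoted elements, is neutral in $D^{(m)}$. So the threads in $Y$ are rigid. By Theorem~\ref{thm:template}, their component $\Gamma$ has at most $c$ labels.

Call a thread \emph{inner} if its label is a linear combination of labels from $\Gamma$. Each neighbour of an inner thread lies in $\Gamma$. So an inner thread outside $\Gamma$ has no neighbour. Let $Q$ consist of the elements of $D$ that can be reached from $\Gamma$ along irregular entries, including those in $\Gamma$. We claim that all of them are inner.

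Otherwise take a shortest path $v_0,\dots,v_n$ of irregular entries from $\Gamma$ to an element that is not inner. Then $v_1,\dots,v_{n-1}$ have no neighbours, and $v_n$ has none in $\Gamma$. By symmetry, let $v_n$ be a column.
\begin{itemize}
\item If $v_0$ is a row, let $(I,J)$ be the whole path, let $j$ be a neighbour of $v_0$ in $D$, and put $v=(A-B)[I,j]$.
\item If $v_0$ is a column, let $(I,J)$ consist of $v_1,\dots,v_n$, let $j=v_0$, and put $v=(D-B)[I,j]$.
\end{itemize}
In both cases $\delta[I,J]=0$, the non-zero entries of $H$ form a path, and $v$ is non-zero exactly in the first row. So $(I,J)$ is admissible, and $H^{-1}v$ is non-zero at $v_n$. Hence the thread \eqref{eq:virtual} is not inner. But it shares a neighbour with $j$, so it lies in $\Gamma$. This proves the claim.

Entries between $Q$ and its complement are not irregular and have $\delta=0$. So they agree with $A$, and $\lambda(Q)\le2c$. Finally, $Y\subseteq Q$ and $Y'\cap Q=\emptyset$.
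\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:essential}]
We may assume $t\ge1$. Let $c$ be the constant of Theorem~\ref{thm:template} for the extension field in Lemma~\ref{lem:border}. Apply Lemma~\ref{lem:find} with $\ell=2c+t$ and a large $m$. Suppose that an independent set of $k$ essential elements exists. We obtain a basis $\Omega$ and a chain, from which we discard the tuples that contain roots.

Choose a basic solution $C$ for which $Z=(C\triangle\Omega)\setminus T$ is smallest, and let $D$ be its matrix. By Lemma~\ref{lem:border}, $Z$ carries no non-empty invertible neutral submatrix, and no essential element lies in a neutral submatrix.

Let $h$ be given by Lemma~\ref{lem:chain}. Let $Y'$ consist of the first elements of $h+1$ fixed tuples, and let $Y$ consist of the first elements of any $h+1$ other tuples. Let $X_0$ be the union of all these tuples. In the minor on $X_0$ defined by $\Omega$ we have $\kappa(Y,Y')>2c+t$. The same then holds in the minor on $X_0\cup Z\cup T$ defined by $\Omega$. As $C$ and $\Omega$ agree outside $Z\cup T$, we get $\kappa(Y,Y')>2c$ in the submatrix of $D$ on $X_0\cup Z$. By Lemma~\ref{lem:local}, this holds on a tuple $X(Y)\supseteq Y\cup Y'$ whose length is bounded independently of $m$.

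Apply Ramsey's theorem to the $(h+2)$-subsets of first elements. We may then assume that, for each $Y$, all first elements before $Y$ have the same entries with $X(Y)$, and so do all first elements after $Y$. Take many consecutive disjoint sets $Y_1,Y_2,\dots$ and a homogeneous subsequence of the tuples $X(Y_n)$. In its triple the elements of $Y$ have equal labels, and $A$, $D$, $B$ agree on $Y'$.

There are finitely many triples of this size. So, for large $m$, a neutral submatrix through a copy of $Y$ in any of the block matrices would already appear in our sequence. This is impossible, since these elements are essential. Now Lemma~\ref{lem:triple} contradicts $\kappa(Y,Y')>2c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:algorithm}}
There are finitely many choices of $|T|$ and $W$, so we fix them. Let $k$ be given by Theorem~\ref{thm:essential}.

A \emph{piece} is a represented matroid that contains some of the roots, together with a list of linearly independent \emph{boundary vectors} in its span. A set $X\subseteq E$ gives a piece whose boundary is a basis of the intersection of the spans of $X$ and $E\setminus X$. This boundary has size $\lambda(X)$. Conversely, two pieces with complementary roots and boundaries of equal size can be \emph{glued} by identifying their boundary vectors.

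The \emph{folio} of a piece is the set of all subspaces that arise as in Definition~\ref{def:instance} when the boundary vectors are added to the roots. The folios of two disjoint sets, and the linear relations among the boundaries, determine the folio of their union. So the problem is solved by dynamic programming along a branch-decomposition of bounded width. For fixed $\omega$, one can find in polynomial time either a decomposition of width at most $3\omega+1$ or a proof that the branch-width exceeds $\omega$ \cite{OS}.

\begin{lemma}\label{lem:unique}
If $M$ has at most one $s$-tangle of order $k$ and $e\in E$, then the same holds for $M\backslash e$ or for $M/e$.
\end{lemma}
\begin{proof}
An $s$-tangle $\cT'$ of either minor induces the $s$-tangle $\{X:\lambda_M(X)<k,\ X-e\in\cT'\}$ of $M$. Suppose that separations $(X,X')$ of $M\backslash e$ and $(Y,Y')$ of $M/e$ each distinguish two $s$-tangles. The Bixby--Coullard inequality \cite{Oxley} gives
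\[
\lambda_M(X\cap Y)+\lambda_M(X'\cap Y')\le\lambda_{M\backslash e}(X)+\lambda_{M/e}(Y)+1\le2k-1 ,
\]
and likewise for $X\cap Y'$ and $X'\cap Y$. By symmetry we may assume that $X\cap Y$ and $X\cap Y'$ have $\lambda_M<k$. Both belong to the tangle of $M\backslash e$ that contains $X$. The tangle that contains $X'$ induces the same tangle of $M$, so it contains them as well. Then three of its members cover $E-e$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:single}
Let $s\ge t$. Instances with at most one $s$-tangle of order $k$ can be solved in polynomial time.
\end{lemma}
\begin{proof}
All tangles of order $k$ can be computed in polynomial time, with membership queries \cite{GS}. So we can find the $s$-tangles among them. We can also test whether a set $S$ is independent. Indeed, each set $X$ with $\lambda(X)<k$ satisfies $\lambda(X)=\kappa(X_1,X_2)$ for some $X_1\subseteq X$ and $X_2\subseteq E\setminus X$ of size less than $k$. So it suffices to examine, for all $X_1,X_2$ of this size, the smallest minimum cut between $S\cup X_1$ and $X_2$.

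We describe a recursive procedure on pairs $(M,S)$, starting with $S=\emptyset$. Throughout, $M$ has at most one $s$-tangle, $S$ is independent in it, and $|S|<k$. If we find a decomposition of bounded width, we solve the instance directly. Otherwise Theorem~\ref{thm:essential} applies, and its tangle is the unique one. The members that contain $S$ and have order $|S|$ are closed under union. So more than $s$ elements lie outside all of them, and we find a non-root $e\notin S$ such that $S+e$ is independent. We make two calls:
\begin{enumerate}
\item $(M',S)$, where $M'$ is a minor given by Lemma~\ref{lem:unique} for $e$;
\item $(M,S+e)$, provided that $|S|+1<k$.
\end{enumerate}
We answer yes if one of the calls does. In the first call $S$ stays independent, because a violating member $X$ would give the member $X+e$ of order at most $|S|$ in $M$. The number of calls is $O(|E|^k)$.

A positive answer is clearly correct. Conversely, let $M$ have a solution and let $S$ consist of essential elements. If $M'$ has a solution, then $S$ is essential in $M'$, and the first call succeeds by induction. Otherwise $e$ is essential. Then $|S|+1<k$ by Theorem~\ref{thm:essential}, and the second call succeeds.
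\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
Pieces with at most $2k$ boundary vectors have finitely many folios. Fix one representative for each, and let $s_0\geq t$ bound their sizes. It suffices to replace an instance with more than $s_0$ elements by a smaller equivalent one.

Start with $X=E$. As long as $X$ has a partition $(X_1,X_2)$ with $|X_1|,|X_2|>s_0$ and $\lambda(X_1)\le2k$, replace $X$ by $X_1$. This is tested by submodular minimization between all pairs of subsets of size $s_0+1$. At the end $|X|>s_0$ and $\lambda(X)\le2k$.

Glue $X$ to any fitting representative, and call the result $M'$. We claim that each separation of $M'$ of order less than $k$ has a side with at most $2s_0$ elements. Otherwise it splits $X$ into parts $X_1,X_2$ with more than $s_0$ elements each. Both $M|X$ and $M/(E\setminus X)$ are minors of $M'$, so
\[
\lambda_M(X_1)+\lambda_M(X_2)=\lambda_M(X)+\lambda_{M|X}(X_1)+\lambda_{M/(E\setminus X)}(X_1)<4k .
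\]
This contradicts the choice of $X$.

Hence $M'$ has at most one $2s_0$-tangle of order $k$, and Lemma~\ref{lem:single} solves it. In this way we learn the answer for $X$ glued to each representative, and thus to each piece. Some representative has the same answers as $X$, and we find it in a finite table. Replacing $X$ by it gives a smaller equivalent instance.
\end{proof}

\section{Effectiveness of the constants}
The proof of Theorem~\ref{thm:template} uses compactness and Higman's lemma, and it gives no estimate for $c(q)$. So Theorem~\ref{thm:algorithm} shows that a polynomial time algorithm exists for each $\F$ and $N$, but it gives no explicit exponent. An explicit bound for $c(q)$ would make the exponent explicit. For graphs the exponent does not depend on the minor \cite{RS13}. Our method does not show this for matroids, because it guesses up to $k-1$ essential elements. It would suffice to locate an inessential element in Theorem~\ref{thm:essential} without guessing.

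\end{document}
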